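\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Arc}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}

\title{Torsion of every order in Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite abelian group is a direct summand of the integral Khovanov
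homology of a knot. In particular, $p$-torsion occurs for every prime~$p$. Our classes come
from the cohomology of a fibre of a Bott--Samelson map for affine $\SL_2$. They can be
tested on crossingless matchings without any division, and this allows us to prescribe the
linear relations between them.

As an application, we find $\Z/N$ as a direct summand for a link with $O(\log N)$ crossings.
Thus torsion primes grow at least exponentially with the crossing number and with the braid
index.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a link in $S^3$ and let $\Kh(L)$ be its Khovanov homology with integer
coefficients~\cite{K1}. Our subject is the torsion of this group. Elements of order $2$ are
very common. Other torsion is scarce, and most of what is known about it goes back to
computer calculations. Bar-Natan~\cite{BN2} found torsion of orders $3$, $4$, $5$ and $7$ for
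the torus knot $T(8,7)$, and further examples appear in~\cite{MPSWY} and~\cite{M}. The result
closest to ours is due to Mukherjee and Sch\"utz~\cite{MS}: for $p\in\{3,5,7\}$ and every $k$,
there is a link whose homology has a direct summand $\Z/p^k$. For a general prime $p>3$, the
conjectural model of Gorsky, Oblomkov and Rasmussen~\cite{GOR} predicts $p$-torsion for torus
knots on $p$ strands. A weak form of their conjecture is proved in~\cite{BGHW}. As far as we
know, the following question has remained open.

\begin{problem}\label{problem}
Is there, for every prime $p$, a knot $K$ such that $\Kh(K)$ has $p$-torsion? More generally,
which finite abelian groups are direct summands of the Khovanov homology of a knot?
\end{problem}

The answer is that all finite abelian groups are (Theorem~\ref{theorem:knots}). If links are
allowed, the examples can be made small: $\Z/2N$ is a direct summand for a link with at most
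$216\log_3N+222$ crossings (Theorem~\ref{theorem:small}). Przytycki and
Sazdanovi\'c~\cite{PS} conjectured, among other things, that the closure of an $n$-braid has
no $p$-torsion for primes $p>n$. Counterexamples to parts of their conjecture are given
in~\cite{MPSWY} and~\cite{M}. We show that no subexponential function of $n$ bounds these
primes (Corollary~\ref{corollary:braid}). This is an analogue for links of Williamson's
torsion explosion for Schubert varieties~\cite{Wi}.

Our construction is related to Shchigolev's work~\cite{Sh} on a Bott--Samelson map $\pi:\Sigma\to G/B$.
He describes $H^\bullet(\pi^{-1}(x))$ by restricting explicit classes from $\Sigma$ and
evaluating them on combinatorial data, where they form a triangular system. No division is
involved, so the description survives a change of coefficients and can detect torsion. We work
with affine $\SL_2$, where the fibre is the Springer fibre of type $(m,m)$. Its second
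cohomology is generated by classes $X_1,\ldots,X_{2m}$ subject to the single relation
$\sum_i(-1)^iX_i=0$. We need only this degree, and we prove what we need directly
(Lemma~\ref{lemma:fibre}). The torsion is then obtained as follows
(Theorem~\ref{theorem:network}):
\begin{enumerate}
\item realise the classes $X_i$ in the homology of a torus link on $2m$ strands;
\item impose relations $X_i=\pm X_j$ by inserting twist regions with three or four crossings;
\item evaluate on crossingless matchings to see that no further relations appear.
\end{enumerate}

The first step rests on known ideas. Khovanov~\cite{K4} identified the cohomology of the
Springer fibre with the centre of his arc algebra. Rozansky~\cite{R} showed that high powers of
the full twist approximate a projective resolution of this algebra (see also~\cite{St}
and~\cite{W}). We include a proof of the weak form that we use. A linear relation between the
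dots on two link components is also the source of the torsion in~\cite{MS}. The main new point
is the third step. We map the complex of the torus braid to a complex with only two terms, so
the rest of the homology never has to be computed.

Here is the plan of the paper. Section~\ref{section:tangles} recalls Bar-Natan's complexes and
the arc algebra. Section~\ref{section:fibre} treats the cohomology of the fibre and introduces
the two-term complex, and Section~\ref{section:twists} compares this complex with full twists.
In Section~\ref{section:networks}, we attach a link and an abelian group to a planar network,
and we prove that the group is a direct summand of the homology of the link.
Section~\ref{section:torsion} contains the solution of Problem~\ref{problem}, the bound on the
number of crossings and an example.

We note that the logarithmic bound is proved for links only. Our knots with a summand $\Z/2N$
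have $O(N^5)$ crossings. We have not tried to optimise either bound.

\section{Tangles and the arc algebra}\label{section:tangles}

\subsection{Dotted cobordisms}
We work over $\Z$ in Bar-Natan's category of crossingless tangles and dotted
cobordisms~\cite[Section~11.2]{BN1}. A sphere equals $0$, a sphere with one dot equals $1$, and
two dots on one component give $0$. A neck equals the sum of the two surfaces obtained by
cutting it and putting a dot on one of the two new discs. We allow finite direct sums and
formal shifts $q^j$, which raise the \emph{internal degree} by $j$. A saddle has degree $1$ and
a dot has degree $2$. This grading is opposite to the usual quantum grading. The symbol $X_p$
denotes the identity cobordism with a dot over the point $p$.

Let $A=\Z[X]/(X^2)$, with $1$ in degree $-1$ and $X$ in degree $1$. A closed diagram with $c$
circles is identified with $A^{\otimes c}$. If $U$ and $U'$ have the same $2n$ endpoints and
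form $c$ circles when glued together, then
\begin{equation}\label{eq:hom}
\Hom(U,U')\simeq q^nA^{\otimes c}.
\end{equation}
A basis consists of the unions of $c$ discs with at most one dot on each.

We write $UU'$ for $U$ placed on top of $U'$ and $\one$ for the identity tangle. The
\emph{through-degree} of a crossingless tangle is the number of its arcs that join the top to
the bottom. It does not increase under composition. Circles can be removed from any object at
the cost of shifts and direct sums.

\subsection{Complexes}
Let $\br D$ be the cube of resolutions of a tangle diagram $D$, with the $0$-resolution in
homological degree $0$. We use the following results of~\cite{BN1}. The construction is
compatible with planar composition, and planar composition preserves homotopy equivalences.
Suppose that $D$ is oriented and has $n_+$ positive and $n_-$ negative crossings. Lower the
homological degree of $\br D$ by $n_-$ and shift the internal degree by a certain amount
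depending only on $n_\pm$. The result is an isotopy invariant up to homotopy equivalence. For
a link $L$, its homology is $\Kh(L)$.

Turning cobordisms upside down and inverting all shifts gives a duality $Z\mapsto Z^\vee$. Up
to a shift, $\br D^\vee$ is the complex of $D$ with all crossings switched. Let $Z$ be a complex
of tangles with $2m$ endpoints at the top and $2m$ at the bottom, and let $\Tr$ denote the braid
closure. Bending cobordisms gives
\begin{equation}\label{eq:closure}
q^{2m}\Tr(Z^\vee)\simeq\Hom(Z,\one).
\end{equation}
A dot on the $i$th closing arc corresponds to a dot on the $i$th strand of $\one$.

Let $p$ and $p'$ be opposite ends of a crossing. By neck cutting, the saddle of this crossing
composed with the reverse saddle is $X_p+X_{p'}$. Hence the reverse saddle is a homotopy
(cf.~\cite{HN})
\begin{equation}\label{eq:slide}
X_p\sim-X_{p'}.
\end{equation}

Finally, consider the positive two-strand braid with $l\ge2$ crossings. Let $D_0$ be the
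identity tangle and let $D_1$ be the other crossingless tangle with the same four ends. Up to a
shift, the complex of this braid is homotopy equivalent to
\begin{equation}\label{eq:twist}
W_l=\big(q^{2l-1}D_0\to q^{2l-2}D_1\to\cdots\to q^2D_1\to D_1\big),
\end{equation}
placed in homological degrees $-l,\ldots,0$ (see~\cite[Section~6.2]{K1}). The first map is the
saddle. The others are alternately $X-X'$ and $X+X'$, where $X$ and $X'$ are the dots on the two
arcs of $D_1$. So the last map is $X+X'$ for $l=3$ and $X-X'$ for $l=4$.

\subsection{The arc algebra}
Fix $m\ge1$. The letters $a$ and $b$ denote crossingless matchings of the points
$1,\ldots,2m$, viewed as tangles with all endpoints at the top. The reflection of $b$ is denoted
by $\bar b$. Khovanov's arc algebra~\cite{K2} is
$$
\Arc=\bigoplus_{a,b}\Hom(a,b),
$$
where we write compositions from left to right. Thus $e_a\Arc e_b=\Hom(a,b)$, where $e_a$ is
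the identity of $a$. Let $X_i\in\Arc$ be the sum over all $a$ of the dots at the $i$th endpoint
of $a$. This element is central.

Let $d(a,b)$ be $m$ minus the number of circles in $\bar ab$. By~\eqref{eq:hom}, the lowest
degree of $e_a\Arc e_b$ is $d(a,b)$. The component of this degree is spanned by the union ofundotted discs, which we denote by $u_{ab}$. Call $b$ and $b'$ \emph{adjacent} if they differ by
one saddle. This saddle is then $u_{bb'}$.

\begin{lemma}\label{lemma:arc}
Let $b$ and $b'$ be adjacent.
\begin{enumerate}
\item We have $u_{bb'}u_{b'b}=(X_i+X_j)e_b\ne0$ for some $i$ and $j$.
\item For any $a$, we have $d(a,b')=d(a,b)\pm1$. If the sign is plus, then
$u_{ab}u_{bb'}=u_{ab'}$.
\end{enumerate}
Moreover, every $u_{ab}$ with $a\ne b$ is a product of saddles. Hence the ring $\Arc$ is
generated by the saddles and the elements $e_a$ and $X_i$.
\end{lemma}

\begin{proof}
Part~(1) is neck cutting. A saddle either splits one circle of $\bar ab$ or merges two. In the
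second case, it joins two discs of $u_{ab}$ into one disc. This proves part~(2).

Let $a\ne b$. Repeatedly delete common arcs of $a$ and $b$ that join neighbouring points. Then
choose an arc of $a$ that joins two neighbouring remaining points. The saddle between the two
arcs of $b$ ending at these points splits a circle of $\bar ab$. It gives an adjacent matching
$b'$ with $d(a,b')=d(a,b)-1$. So $u_{ab}=u_{ab'}u_{b'b}$, and we apply induction on $d(a,b)$.
\end{proof}

\subsection{Bimodules}
For a tangle $Z$ with $2m$ endpoints at the top and $2m$ at the bottom, we consider the graded
$\Arc$-bimodule
$$
\Phi(Z)=\bigoplus_{a,b}\Hom(a,Zb).
$$
We have $\Phi(\one)=\Arc$ and $\Phi(q^ma\bar b)=\Arc e_a\otimes e_b\Arc$. Let $\PP$ be the class
of finite direct sums of shifts of the tangles $a\bar b$. These are the objects of
through-degree zero, and $\Phi$ takes them to projective bimodules. Moreover,
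\begin{equation}\label{eq:yoneda}
\Phi:\Hom(U,Z)\stackrel\sim\longrightarrow\Hom_{\Arc\text{-}\Arc}(\Phi(U),\Phi(Z))
\quad\text{for }U\in\PP.
\end{equation}
Indeed, for $U=q^ma\bar b$ both sides are identified with $e_a\Phi(Z)e_b$, the left one by
bending cobordisms and the right one by evaluation at $e_a\otimes e_b$.

\section{Cohomology of the fibre}\label{section:fibre}

\subsection{A basis in degree two}
This paragraph explains the geometric meaning of the next lemma and is not used in the proofs. The
Springer fibre of type $(m,m)$ is a fibre of a Bott--Samelson map for affine $\SL_2$. Its
irreducible components are labelled by the matchings $a$ and have cohomology rings
$e_a\Arc e_a$. Restriction to the components identifies the cohomology of the fibre with the
centre of $\Arc$ (see~\cite{K4}). The elements $X_i$ come from the ambient Bott--Samelson
variety. As in~\cite[Section~4.6]{Sh}, we select some of these classes and check their
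independence by a triangular system of evaluations.

We set $r=\sum_{i=1}^{2m}(-1)^iX_i$.

\begin{lemma}\label{lemma:fibre}
We have $r=0$ in $\Arc$. For any commutative ring $R$, the elements $X_2,\ldots,X_{2m}$ are
linearly independent in $\Arc\otimes R$. Thus a linear form $\sum_ic_iX_i$ over $R$ vanishes in
$\Arc\otimes R$ if and only if it is a multiple of $r$.
\end{lemma}

\begin{proof}
The dots on the arcs of $a$ form a basis of the degree two part of $e_a\Arc e_a$. In
$\sum_ic_iX_ie_a$, the coefficient of the dot on the arc with ends $i$ and $j$ is $c_i+c_j$.
Every arc joins an odd point to an even one, whence $r=0$.

For each $i<2m$, some matching contains the arc with ends $i$ and $i+1$. So a vanishing form
satisfies $c_i+c_{i+1}=0$ for all $i<2m$. If $c_1=0$, this is a unitriangular system for
$c_2,\ldots,c_{2m}$.
\end{proof}

\subsection{The two-term complex}
Using~\eqref{eq:yoneda}, we define the complex
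$$
P=\Big(\bigoplus_{a\ne b}q^{m+d(a,b)}a\bar b\longrightarrow\bigoplus_aq^ma\bar a\Big)
$$
in homological degrees $-1$ and $0$. Its differential is given on bimodules by
$$
e_a\otimes e_b\mapsto u_{ab}\otimes e_b-e_a\otimes u_{ab}.
$$
The multiplication maps $\Arc e_a\otimes e_a\Arc\to\Arc$ define a chain map $\mu:P\to\one$. We
get
\begin{equation}\label{eq:test}
\Hom(P,\one)=\Big(\bigoplus_ae_a\Arc e_a\longrightarrow
\bigoplus_{a\ne b}q^{-d(a,b)}e_a\Arc e_b\Big)
\end{equation}
in homological degrees $0$ and $1$. Up to sign, its differential is
$(z_a)\mapsto(u_{ab}z_b-z_au_{ab})$. The element $\mu$ corresponds to $\sum_ae_a$. We shall use
two properties of~\eqref{eq:test}:
\begin{enumerate}
\item[(P1)] both terms are concentrated in nonnegative internal degrees;
\item[(P2)] the elements of internal degree $0$ in the first term are the sums
$\sum_a\lambda_ae_a$, and the differential of such a sum has the components
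$\pm(\lambda_b-\lambda_a)u_{ab}$.
\end{enumerate}

\section{Full twists}\label{section:twists}

The aim of this section is to factor $\mu$ through the complex of a braid.
Lemmas~\ref{lemma:range} and~\ref{lemma:identity} are a form of Rozansky's result~\cite{R}. Let
$T_n$ be the positive full twist on $n$ strands, written with $n(n-1)$ crossings.

\subsection{The top homological degrees}
Put $c_2=0$ and $c_n=c_{n-2}+n(n-1)$ for even $n\ge4$.

\begin{lemma}\label{lemma:range}
Let $n\ge2$ be even and $k\ge0$. Then $\br{T_n^k}$ is homotopy equivalent to a bounded complex
in which all summands of positive through-degree lie in homological degrees at most
$k(n^2/2-2)+c_n$.
\end{lemma}

\begin{proof}
Say that a complex has \emph{height at most $h$} if it is homotopy equivalent to a bounded
complex whose summands of positive through-degree lie in degrees at most $h$. This property is
preserved by termwise split extensions and by composition with crossingless tangles.

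The claim is clear for $k=0$. For $n=2$, it follows from~\eqref{eq:twist}. Let $n\ge4$ and
$k\ge1$. The $0$-resolution of $T_n$ is $\one$. Every other resolution has the form $\cup_iU$,
where $\cup_i$ has an arc joining the top points $i$ and $i+1$ together with $n-2$ through
strands. Thus $\br{T_n^k}$ is an iterated extension of $\br{T_n^{k-1}}$ and of complexes
$\br{T_n^{k-1}\cup_iU}$ whose homological degree is raised by at most $n(n-1)$. The complex
$\br{T_n^{k-1}}$ satisfies the required bound by induction on $k$.

The tangle $T_n^{k-1}\cup_i$ is isotopic to $\cup_iT_{n-2}^{k-1}$. Orient all through strands
upwards and orient the remaining arc arbitrarily. Then the first diagram has $(k-1)(2n-2)$
negative crossings and the second has none. By induction on $n$, the other pieces of the
extension therefore have height at most
$$
(k-1)\Big(\frac{(n-2)^2}2-2\Big)+c_{n-2}+(k-1)(2n-2)+n(n-1)
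=(k-1)\Big(\frac{n^2}2-2\Big)+c_n.\qedhere
$$
\end{proof}

From now on, we take $n=2m$ and $k=m^3$. As $j(2j-1)\le j^3-(j-1)^3$ for all $j$, we get
\begin{equation}\label{eq:k}
c_{2m}=2\sum_{j=2}^mj(2j-1)\le2k-2.
\end{equation}
Orient the strands of $T_{2m}^k$ alternately up and down. This gives $2m^2k$ negative crossings.
The orientation extends to $T_{2m}^kb$ for every matching $b$, and this tangle is isotopic to
$b$.

Let $F$ be the complex provided by Lemma~\ref{lemma:range}, with its homological degree lowered
by $2m^2k$. By the previous paragraph, we can shift its internal degree so that
\begin{equation}\label{eq:Fb}
Fb\text{ is homotopy equivalent to }b\text{ for all }b.
\end{equation}
The summands of $F$ of positive through-degree lie in degrees at most $c_{2m}-2k$.
By~\eqref{eq:k}, we get
\begin{equation}\label{eq:FP}
F^i\in\PP\quad\text{for }i\ge-1.
\end{equation}

\subsection{The homology bimodule}

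\begin{lemma}\label{lemma:identity}
The homology of $\Phi(F)$ is concentrated in homological degree $0$, and it is isomorphic to
$\Arc$ as a graded bimodule.
\end{lemma}

\begin{proof}
By~\eqref{eq:Fb}, the complex $\Phi(F)e_b$ of graded left modules is homotopy equivalent to
$\Arc e_b$. This proves the first claim. It also shows that the homology is freely generated as
a left module by an element $\nu=\sum_b\nu_b$, where $\nu_b=e_b\nu_be_b$ has degree $0$. The
rule $\nu h=\varphi(h)\nu$ defines a graded ring endomorphism $\varphi$ of $\Arc$ that fixes all
$e_b$. We shall change the signs of the $\nu_b$ so that $\varphi$ becomes the identity.

The left and right actions of $X_i$ on $\Phi(F)$ are given by dots at the two ends of the $i$th
strand of $T_{2m}^k$. This strand passes through an even number of crossings.
By~\eqref{eq:slide}, the two actions agree on homology. Thus $\varphi(X_i)=X_i$.

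For degree reasons, $\varphi(u_{ab})=\eps_{ab}u_{ab}$ with $\eps_{ab}\in\Z$. If $b$ and $b'$ are
adjacent, then $\eps_{bb'}\eps_{b'b}=1$ by Lemma~\ref{lemma:arc}(1). Since each $u_{ab}$ with
$a\ne b$ is a product of saddles, all $\eps_{ab}$ equal $\pm1$. Fix a matching $a$ and replace
every $\nu_b$ by $\eps_{ab}\nu_b$. After this change, $\eps_{ab}=1$ for all $b$.

Now let $b$ and $b'$ be adjacent, and name them so that $d(a,b')=d(a,b)+1$. By
Lemma~\ref{lemma:arc}(2), we have $u_{ab}u_{bb'}=u_{ab'}$. Hence $\eps_{bb'}=1$, and then also
$\eps_{b'b}=1$. So $\varphi$ fixes all generators of $\Arc$.
\end{proof}

\subsection{Factorisation}
We regard $r$ also as an element of $\Hom(\one,\one)$, where it is nonzero.

\begin{proposition}\label{proposition:factor}
There exist chain maps $\psi:P\to F$ and $g:F\to\one$ of degree zero such that
$g\circ\psi=\mu$ and $r\circ g=0$.
\end{proposition}

\begin{proof}
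By~\eqref{eq:yoneda} and~\eqref{eq:FP}, it suffices to construct the maps and to check the
identities on bimodules. Let $d^i$ be the differentials of $\Phi(F)$ and let $Y=\ker d^0$. In
positive degrees, the bounded complex $\Phi(F)$ is exact and consists of projective bimodules.
Hence $Y$ is a direct summand of $\Phi(F^0)$. We define $g$ as the composition
$$
\Phi(F^0)\longrightarrow Y\longrightarrow Y/\im d^{-1}\simeq\Arc,
$$
where the first map is a projection and the isomorphism comes from
Lemma~\ref{lemma:identity}. Then $g\circ d^{-1}=0$, so $g$ is a chain map. We have $r\circ g=0$,
because $r$ acts on $\Arc$ by zero (Lemma~\ref{lemma:fibre}).

As $\Phi(P^0)$ is projective, $\mu$ lifts to a map $\psi^0:\Phi(P^0)\to Y$. Its composition with
the differential of $P$ takes values in the kernel of $Y\to\Arc$, which is $\im d^{-1}$. As
$\Phi(P^{-1})$ is projective, this composition lifts to a map
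$\psi^{-1}:\Phi(P^{-1})\to\Phi(F^{-1})$.
\end{proof}

\section{Networks}\label{section:networks}

\subsection{The link and the group of a network}
A \emph{network} $\NN$ is a figure in the plane made of finitely many pieces of the following
three kinds.
\begin{itemize}
\item \emph{Boxes.} These are disjoint rectangles. A box $v$ has $2m_v\ge2$ marked points on its
top side and the same number on its bottom side.
\item \emph{Strands.} For every $v$ and $i$, there is an arc joining the $i$th top point of $v$
to its $i$th bottom point. These arcs are disjoint and run outside the boxes.
\item \emph{Bridges.} These are disjoint arcs with ends at interior points of strands. They
meet neither the strands nor the boxes elsewhere. Each bridge $\beta$ has a sign
$\eps_\beta=\pm1$.
\end{itemize}
On the sphere, each box with its strands is the usual picture of a braid closure.

The link $L(\NN)$ is obtained as follows. We put the braid $T_{2m_v}^{-m_v^3}$ into each box
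$v$. A neighbourhood of a bridge $\beta$ meets the strands in two arcs, which we regard as the
tangle $D_1$. We replace them by the twist region with complex $W_{l(\beta)}$, where
$l(\beta)=4$ if $\eps_\beta=1$ and $l(\beta)=3$ if $\eps_\beta=-1$. So the twists run along the
bridge.

Let $\Lambda$ be the free abelian group with one generator $x_s$ for each strand $s$. We write
$x_{v,i}$ for the generator of the $i$th strand of $v$. For a box $v$ and for a bridge $\beta$
joining strands $s$ and $s'$, we set
$$
r_v=\sum_{i=1}^{2m_v}(-1)^ix_{v,i},\qquad \ell_\beta=x_s-\eps_\beta x_{s'}.
$$
The group $G(\NN)$ is the quotient of $\Lambda$ by all the elements $r_v$ and $\ell_\beta$.

\subsection{The direct summand}

\begin{theorem}\label{theorem:network}
The group $G(\NN)$ is isomorphic to a direct summand of $\Kh(L(\NN))$ contained in a single
bidegree.
\end{theorem}

\begin{proof}
Let $Z$ stand for one of $\one$, $F$, $P$, and write $Z_v$ for this complex when $m=m_v$. Let
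$C(Z)$ be the complex of graded abelian groups obtained by inserting $q^{2m_v}Z_v^\vee$ into
each box $v$ and $W_{l(\beta)}$ at each bridge $\beta$. Up to a shift, $C(F)$ computes
$\Kh(L(\NN))$. Proposition~\ref{proposition:factor} gives chain maps of degree zero
\begin{equation}\label{eq:maps}
C(\one)\longrightarrow C(F)\longrightarrow C(P).
\end{equation}
By~\eqref{eq:closure}, the part of $C(Z)$ where all bridges are in homological degree $0$ is
$\bigotimes_v\Hom(Z_v,\one)$. On these parts, the maps~\eqref{eq:maps} are the precompositions
with $g$ and $\psi$. We write bidegrees with the homological degree first.

\smallskip
\emph{Step 1: the classes.} The complex $C(\one)$ vanishes in positive homological degrees, and
its term of degree $0$ is $\bigotimes_v\Hom(\one,\one)$. Sending $x_s$ to the dot on the strand
$s$, we take each $\xi\in\Lambda$ to a cycle of bidegree $(0,2)$ in $C(\one)$. Let
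$\theta(\xi)\in H^{0,2}(C(F))$ be the class of its image.

The last map of $W_{l(\beta)}$ shows that $\ell_\beta$ is a boundary in $C(\one)$. The image of
$r_v$ in $C(F)$ is zero, as $r\circ g=0$. Thus we get a homomorphism
$$
\theta:G(\NN)\longrightarrow H^{0,2}(C(F)).
$$
Let $\mathbf a=(a_v)$ run through the choices of one matching for each box, and put
$e_{\mathbf a}=\bigotimes_ve_{a_v}$. As $g\circ\psi=\mu$, the image of $\xi$ in $C(P)$ is
$\sum_{\mathbf a}\xi e_{\mathbf a}$. Here $x_{v,i}$ acts as $X_i$ on the factor labelled by $v$.

\smallskip
\emph{Step 2: the chains of bidegree $(-1,2)$ in $C(P)$.} A summand of $C(P)$ is specified by
choosing a summand of $P_v^\vee$ in degree $i_v\in\{0,1\}$ for every box, and the term of
$W_{l(\beta)}$ in degree $-t_\beta$ for every bridge. Its homological degree is $i-t$, where
$i=\sum_vi_v$ and $t=\sum_\beta t_\beta$. Let $n_0$ be the number of bridges with
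$t_\beta=l(\beta)$, that is, the number of bridges where $D_0$ is chosen.

If $n_0=0$, our summand is a tensor product of summands of the complexes~\eqref{eq:test},
shifted by $q^{2t}$. By~(P1), its internal degrees are at least $2t$. A bridge with
$t_\beta=l(\beta)$ contributes the shift $2t_\beta-1$ instead of $2t_\beta$. Moreover, replacing
$D_1$ by $D_0$ changes the number of circles by one, so it lowers the least degree by at most
one more. Hence, in general, the internal degrees of the summand are at least $2t-2n_0$.

Suppose that the summand has a nonzero element of bidegree $(-1,2)$. Then $t-n_0\le1$. On the
other hand, $t\ge3n_0$, since all $l(\beta)\ge3$. So $n_0=0$ and $t\le1$. As $i-t=-1$, we get
$t=1$ and $i=0$. By~(P2), every chain of bidegree $(-1,2)$ has the form
\begin{equation}\label{eq:y}
y=\sum_\beta\sum_{\mathbf a}\lambda_{\beta,\mathbf a}\,\tau_\beta e_{\mathbf a}.
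\end{equation}
Here the symbol $\tau_\beta$ indicates that $t_\beta=1$ and that all other bridges are in
degree $0$.

\smallskip
\emph{Step 3: there are no further relations.} Let $M\ge0$ be an integer and $R=\Z/M\Z$. Suppose
that $\xi\in\Lambda$ satisfies $\theta(\xi)\in M\cdot H^{0,2}(C(F))$. Passing to
$C(P)\otimes R$, we get
$$
\sum_{\mathbf a}\xi e_{\mathbf a}=dy,
$$
where $y$ has the form~\eqref{eq:y} with coefficients in $R$.

Fix $\beta$ and $v$, and consider the components of this equation with $t=t_\beta=1$ and
$i=i_v=1$. They vanish on the left-hand side. On the right-hand side, they arise only from the
differential of the box $v$ applied to the terms of $y$ that contain $\tau_\beta$. By~(P2),
$\lambda_{\beta,\mathbf a}$ does not depend on $a_v$. This holds for all $v$, so
$\lambda_{\beta,\mathbf a}=\lambda_\beta$ depends only on $\beta$.

The components with $t=i=0$ now give
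$$
\Big(\xi-\sum_\beta\pm\lambda_\beta\ell_\beta\Big)e_{\mathbf a}=0\quad\text{for all }\mathbf a,
$$
with signs that do not depend on $\mathbf a$. Dots belonging to different boxes are linearly
independent, so we can apply Lemma~\ref{lemma:fibre} to each box separately. It shows that the
form in brackets is an $R$-linear combination of the $r_v$. Hence the image of $\xi$ in
$G(\NN)$ belongs to $M\cdot G(\NN)$.

For $M=0$, this means that $\theta$ is injective. For $M>0$, it means that the image of $\theta$
is a pure subgroup. A pure subgroup of a finitely generated abelian group is a direct summand.
\end{proof}

\section{Realisation of finite abelian groups}\label{section:torsion}

\subsection{Knots}
Consider the network with one box and $2m$ strands, all closed on the same side. For each
$i<2m$, join the strands $i$ and $i+1$ by a bridge with sign $-1$. We denote the corresponding
link by $K_m$. The braid in the box is pure, and each twist region with three crossings
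transposes two neighbouring strands. The product of these transpositions is a cycle of length
$2m$. So $K_m$ is a knot.

\begin{corollary}\label{corollary:cyclic}
The group $\Z/2m$ is a direct summand of $\Kh(K_m)$.
\end{corollary}

\begin{proof}
The bridges give $x_{i+1}=-x_i$, and the relation of the box becomes $-2mx_1=0$. It remains to
apply Theorem~\ref{theorem:network}.
\end{proof}

A base point makes the cube of resolutions of a knot diagram a complex of $A$-modules. The next
lemma is a standard property of diagrams whose crossings all have the same sign
(cf.~\cite{K3}). We ignore shifts in it and in the theorem that follows.

\begin{lemma}\label{lemma:free}
There is an isomorphism $\br{K_m}\simeq A\oplus C_m$ of complexes of $A$-modules, where the
first summand is concentrated in one homological degree.
\end{lemma}

\begin{proof}
Orient $K_m$ upwards in the box. The two arcs of each twist region then run in opposite
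directions along the bridge. So at every crossing of our diagram, the oriented resolution is
the $1$-resolution. Hence the top term of $\br{K_m}$ is the tensor product of copies of $A$
labelled by the Seifert circles.

Each crossing joins two different Seifert circles $c$ and $c'$. The corresponding map into the
top term is a comultiplication, and its image is the ideal generated by $X_c+X_{c'}$. The Seifert
graph is connected and bipartite, so the top homology is isomorphic to $A$. This module is
free. Thus the projection of $\br{K_m}$ onto it has an $A$-linear section, which is a chain map
because it lands in the top term.
\end{proof}

\begin{theorem}\label{theorem:knots}
Every finite abelian group is isomorphic to a direct summand of $\Kh(K)$ for some knot $K$.
\end{theorem}

\begin{proof}
For odd $N$, the group $\Z/N$ is a direct summand of $\Z/2N$. So it suffices to consider the
groups $\Z/2m_1\oplus\cdots\oplus\Z/2m_h$. Let $K$ be the connected sum of
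$K_{m_1},\ldots,K_{m_h}$, taken at the base points. Comparing the cubes of resolutions and
applying Lemma~\ref{lemma:free}, we get
$$
\br K\simeq(A\oplus C_{m_1})\otimes_A\cdots\otimes_A(A\oplus C_{m_h}).
$$
This complex has the direct summand $C_{m_1}\oplus\cdots\oplus C_{m_h}$. As $A$ is torsion free,
the torsion of $\Kh(K_m)$ lies in the homology of $C_m$. By Corollary~\ref{corollary:cyclic},
this homology has the direct summand $\Z/2m$.
\end{proof}

\subsection{Links with few crossings}
We now use the relation of a box with four strands to perform arithmetic. Suppose that two
strands $s$ and $s'$ of a network $\NN$ can be joined by an arc avoiding the rest of $\NN$. A
\emph{coupler of type $u\in\Z$ from $s$ to $s'$} is a collection of new boxes, strands and
bridges that can be drawn in a thin neighbourhood of any such arc, and whose addition changes
$G(\NN)$ to $G(\NN)/(x_{s'}-ux_s)$. For example, a bridge with sign $\eps$ is a coupler of type
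$\eps$.

\begin{lemma}\label{lemma:coupler}
Let $\eps=\pm1$. Couplers of types $u_1$ and $u_2$, one box with four strands and two bridges
can be combined into a coupler of type $\eps u_1(2-u_2)$.
\end{lemma}

\begin{proof}
Draw $s$ on the left, $s'$ on the right and the box between them. Close its strands $1,2,3$ to
the left and its strand $4$ to the right. A horizontal line then meets, in this order, the
strands $s,3,2,1$, the box, and the strands $4,s'$. We add the following pieces between
neighbouring strands:
\begin{itemize}
\item the coupler of type $u_1$ from $s$ to $3$;
\item a bridge with sign $-1$ between $3$ and $2$;
\item the coupler of type $u_2$ from $2$ to $1$;
\item a bridge with sign $\eps$ between $4$ and $s'$.
\end{itemize}
The relations $x_3=u_1x_s$, $x_2=-x_3$, $x_1=u_2x_2$ and $x_4=x_1-x_2+x_3=(2-u_2)x_3$ eliminate
the four new generators. The remaining relation is $x_{s'}=\eps u_1(2-u_2)x_s$.
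\end{proof}

\begin{theorem}\label{theorem:small}
For every $N\ge1$, there is a link $L$ with a connected diagram having at most
$216\log_3N+222$ crossings such that $\Z/2N$ is a direct summand of $\Kh(L)$.
\end{theorem}

\begin{proof}
Suppose that we have couplers of types $u$ and $-u$. We apply Lemma~\ref{lemma:coupler} with
$(u_1,u_2)=(u,-1)$, $(1,-u)$ or $(1,u)$, using a single bridge for the type $\pm1$. This gives
couplers of types $\pm3u$, $\pm(u+2)$ and $\pm(u-2)$ respectively. Each such step uses the old
coupler once and adds one box and three bridges. The box contains $T_4^{-8}$, which has $96$
crossings. So a step adds at most $108$ crossings.

Every odd $u\ge3$ equals $3u'$, $3u'+2$ or $3u'-2$ for an odd $u'\ge1$, and then
$u'-1\le(u-1)/3$. Hence we can pass from a single bridge to a coupler of type $2N+1$ in at most
$2(1+\log_3N)$ steps.

Finally, take a box with two strands and add this coupler from the first strand to the second.
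The relations are $x_2=x_1$ and $x_2=(2N+1)x_1$, so the group of the network is $\Z/2N$. The
diagram is connected and has at most $2+4+216(1+\log_3N)$ crossings. Now we apply
Theorem~\ref{theorem:network}.
\end{proof}

\begin{corollary}\label{corollary:braid}
For every prime $p$, there is a braid on at most $216\log_3p+223$ strands whose closure has
$p$-torsion in its Khovanov homology.
\end{corollary}

\begin{proof}
A connected diagram with $c$ crossings has at most $c+1$ Seifert circles. By Yamada's
theorem~\cite{Y}, the braid index of a link does not exceed the number of Seifert circles in
any of its diagrams. We apply Theorem~\ref{theorem:small} with $N=p$.
\end{proof}

\subsection{An example}
Let us apply Lemma~\ref{lemma:coupler} four times, with the following data:
$$
\begin{array}{c|cccc}
(u_1,u_2,\eps)&(1,-1,-1)&(1,-3,-1)&(1,-5,1)&(7,-1,-1)\\ \hline
\text{type}&-3&-5&7&-21
\end{array}
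$$
We add the last coupler between the strands of a box with two strands. The relations are
$x_2=x_1$ and $x_2=-21x_1$, so the group of this network is $\Z/22$. We obtain a link with at
most $438$ crossings whose Khovanov homology has the direct summand $\Z/11$.

\end{document}
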